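# Holant Problems for Random Regular Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an average-case dichotomy theorem for Holant Problems on 3-regular graphs with a nonnegative symmetric vertex function. Either the problem is solvable in polynomial time on every graph, or no polynomial-time algorithm is correct on a constant fraction of the graphs, unless $k$-Clique has a randomized fixed-parameter algorithm. The same hardness holds for counting vertex covers of 3-regular graphs. For every $d\ge3$ it also holds on $d$-regular graphs for counting perfect matchings, and for almost every integer edge function. The proof uses three techniques: (1) undetectable planting of a worst-case network of long wires; (2) finite differences over edge switchings, which replace interpolation; and (3) a fault-tolerant grid, which absorbs interference from the rest of the graph.

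## 1. Introduction

Let $G=(V,E)$ be a $d$-regular graph, where $d\ge 3$ is fixed. A symmetric vertex function $f=[f_0,\dots,f_d]$ and a symmetric edge function $g=[g_0,g_1,g_2]$ are listed by the Hamming weight of their input. They define the sums

$$\mathrm{Holant}_f(G)=\sum_{\xi:E\to\{0,1\}}\ \prod_{v\in V}f(\xi|_{E(v)}),\qquad Z_g(G)=\sum_{\sigma:V\to\{0,1\}}\ \prod_{\{u,v\}\in E}g_{\sigma(u)+\sigma(v)}.$$

For example, $f=[0,1,0,\dots,0]$ counts perfect matchings, $g=[0,1,1]$ counts vertex covers, and $g=[a,1,a]$ gives the Ising model.

The worst-case complexity of these sums is known. Kowalczyk and Cai [14] proved a dichotomy for complex edge functions on 3-regular graphs and later treated all degrees [4]. Cai, Guo and Williams [3] classified all sets of symmetric Boolean signatures. Recent preprints classify arbitrary Boolean signatures [16] and arbitrary finite domains [24].

These theorems do not say whether hard instances are common. Their reductions fill a graph with small gadgets attached through a few edges, while a random regular graph is a locally tree-like expander. We ask whether the problems stay hard on such graphs.

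An algorithm *solves a problem on a constant fraction* of the $d$-regular graphs if, for some $\varepsilon>0$ and all large even $n$, it is correct with probability at least $\varepsilon$. The probability is over its coins and a uniformly random simple $d$-regular graph on $n$ labeled vertices. We call a problem **W[1]-hard on average** if any such polynomial-time algorithm yields a randomized algorithm for $k$-Clique on all $N$-vertex graphs, running in time $C(k)N^{O(1)}$ with $C$ computable. Since $k$-Clique is W[1]-complete [8], this would give all of W[1] randomized fixed-parameter algorithms. We do not assume the Exponential Time Hypothesis, whose refutation has recently been announced (see [26]).

Our main theorem is the following.

**Theorem 1.1.** *Let $f=[f_0,f_1,f_2,f_3]$ have nonnegative algebraic entries. If*
$$f_0f_2+f_1f_3=f_1^2+f_2^2,$$
*then $\mathrm{Holant}_f$ is computable in polynomial time on all 3-regular graphs. Otherwise it is W[1]-hard on average.*

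The reduction works in every degree, and also for signed and complex weights.

**Theorem 1.2.** *For every $d\ge3$, counting the perfect matchings and counting the matchings of a $d$-regular graph are both W[1]-hard on average.*

**Theorem 1.3.** *Let $g$ have algebraic entries, let $\Delta=g_0g_2-g_1^2$, and suppose $g_1\Delta\ne0$. Then $Z_g$ is W[1]-hard on average on $d$-regular graphs in each of the following cases.*

1. *The entries are algebraic integers, and some prime ideal divides $\Delta$ but not $\Theta=g_0^d+2g_1^d+g_2^d$.*
2. *$d=3$, the entries are nonnegative, and $\Delta>0$.*
3. *$d=3$ and $g=[0,1,1]$.*

*For each $d\ge 3$, case 1 covers a subset of $\mathbb Z^3$ of density one.*

Case 2 includes the ferromagnetic Ising model at every algebraic interaction strength, including the critical one. Case 3 has a fully polynomial approximation scheme [22], so its hardness lies in the low-order digits. We do not prove #P-hardness on average, and Theorem 1.3 does not cover every hard edge function of [14]. Both questions remain open.

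Earlier worst-case to average-case reductions for counting rely on low-degree polynomials in many independent random entries. This is how the permanent over large fields [15, 5] and the Sherrington–Kirkpatrick partition function [10] are treated. It is also how small subgraphs are counted in Erdős–Rényi graphs [2, 7, 12], following [11]. Our input has no random weights, its degree is constant, and almost all of its vertices have the same local neighborhood. We know of no published worst-case to average-case reduction for these sums on random regular graphs of fixed degree.

Our proof has three ingredients.

1. **Planting.** Any small network whose wires have length a large multiple of $\log n$ can be hidden in a random regular graph. This is a likelihood ratio computation, in the spirit of [18].
2. **Finite differences.** In the basis of the loop expansion [6], a wire carries a signal that decays exponentially with its length. We place switches along the wires and take an alternating sum over constantly many settings. This cancels exactly every term that misses a class of switches. It is a form of the inclusion–exclusion over color classes used in [2, 7].
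3. **Fault tolerance.** Signals can also leak through the random part of the graph. A leak costs only a fixed power of $n$, while there are $N^k$ candidate cliques. We use a redundant version of Marx's grid tiling [17], in which a false solution needs $k$ leaks.

Section 2 fixes notation and isolates the property of a signature that the reduction needs, which we call being *steady*. Section 3 proves that steady signatures are hard on average. Section 4 treats nonnegative signatures and proves Theorems 1.1 and 1.2. Section 5 treats complex edge functions and proves Theorem 1.3.

## 2. Notations and Background

We identify a signature $f$ with a symmetric multilinear form $f(u_1,\dots,u_d)$ on $\mathbb C^2$, and with the polynomial
$$f(u)=f(u,\dots,u)=\sum_j\binom dj f_j\,x^{d-j}y^j,\qquad u=(x,y).$$
The Holant is invariant under a complex orthogonal change of basis [20]. Multiplying $f$ by $\lambda$ multiplies the Holant by $\lambda^n$. A *normal form* of $f$ is a signature
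$$[1,0,t,s,\dots]$$
with algebraic entries, obtained from $f$ by these two operations. We write $Z(G)$ for the Holant of the normal form. An edge or half-edge assigned 1 is *active*. In a normal form, a vertex with exactly one active half-edge has value zero.

We fix a number field containing all the numbers involved, and an absolute value $|\cdot|$ on it. This either comes from an embedding into $\mathbb C$ or is a positive power of a $\mathfrak p$-adic absolute value. In both cases, distinct integers in $[N]=\{1,\dots,N\}$ are at distance at least $N^{-O(1)}$. The integer of $[N]$ nearest to a given field element can be found in polynomial time.

Throughout, $n$ is even. In the *configuration model*, each of $n$ vertices has $d$ half-edges, and all half-edges are paired uniformly at random. We use these standard facts [23].

- The graph is simple with probability bounded away from zero, and conditioned on this it is uniform.
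- The numbers $C_i$ of cycles of length $i\ge1$ converge to independent Poisson variables with means $\lambda_i=(d-1)^i/(2i)$.
- A fixed graph with more edges than vertices has $O(1/n)$ copies in expectation.

### 2.1 Fragments

A *fragment* is a set of $r$ vertices in which some half-edges are paired. The other half-edges are *free*. Put the normal form at every vertex and sum over the assignments to the internal edges. This gives the signature $\Lambda(\zeta)$ of the fragment, a function of the assignment $\zeta$ to its free half-edges.

To *plant* a fragment, place it on uniformly random vertices of $[n]$, with uniformly random labels on their half-edges. Then pair all remaining half-edges uniformly. The resulting graph satisfies
$$Z(G)=\langle\Lambda,T\rangle=\sum_\zeta\Lambda(\zeta)T(\zeta),$$
where $T$ is the signature of the random remainder. Fragments with the same vertices and the same free half-edges can be planted with the same $T$.

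Let $|\zeta|$ be the Hamming weight of $\zeta$, and define
$$z=n^{-1/(4d+4)},\qquad \|\Psi\|=\sum_\zeta|\Psi(\zeta)|\,z^{|\zeta|}.$$
Let $\mathbf 1$ be the signature with value 1 on the all-zero assignment and 0 elsewhere.

**Definition 2.1.** A normal form is *steady* if $0<|t|<1$, all its entries have absolute value at most 1, and there are numbers $Y_n>0$ and $C_0$ with the following properties.

- **(S1)** For each $\eta>0$ there is $c>0$ such that, in the configuration model, $\Pr[\,|Z(G)|\ge cY_n]\ge1-\eta$ for all large $n$.
- **(S2)** Let $n$ be large. Let $\Psi$ be a linear combination of signatures of fragments that have the same $r\le n^{1/10}$ vertices and the same free half-edges. Then $\mathbb E|\langle\Psi,T\rangle|\le C_0\|\Psi\|Y_n$.

Condition (S2) says that each signal leaking out of a fragment costs a factor $z$.

## 3. Planting Techniques

### 3.1 Planting long wires

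**Lemma 3.1.** *Suppose a fragment with $r\le n^{1/10}$ vertices is obtained from a forest by adding paths. Suppose each path joins two free half-edges and has between $3\log_2n$ and $\log^2n$ new vertices. Then the planted graph is within total variation distance $O(n^{-1/4})$ of the configuration model.*

*Proof.* We build the fragment in at most $r$ steps. Each step adds an isolated vertex, a leaf, or one of the paths. Condition on everything placed before a step. Let $\mu$ and $\mu'$ be the laws of the completed graph without and with that step. It suffices to show that their distance is $O(n^{-0.4})$.

Adding an isolated vertex changes nothing. Adding a leaf conditions one half-edge to be paired with an unplaced vertex, an event of probability $1-O(r/n)$.

Now consider a path with $L$ new vertices. It is a uniformly random sequence $P$ of distinct unplaced vertices, each with an entry and an exit half-edge. Let $Q$ be the number of unpaired half-edges before the step. Under $\mu$, any $j$ disjoint pairs are all present with probability $p_j=\prod_{i<j}(Q-1-2i)^{-1}$.

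Let $P,P'$ be independent random paths, and let $\kappa$ be the number of edges they share. Call them *compatible* if their union is a partial pairing. Then
$$1+\chi^2(\mu'\,\|\,\mu)=\mathbb E\Big[1_{\rm compatible}\,\frac{p_{2L+2-\kappa}}{p_{L+1}^2}\Big]\le\big(1+O(L^2/n)\big)\,\mathbb E\big[1_{\rm compatible}\,Q^\kappa\big].$$

Fix $P$ and expose the vertices of $P'$ one at a time. A specified half-edge is chosen as an entry with probability at most $1/Q'$, where $Q'=d(n-r-L)$. Note that $(Q/Q')^{L+1}=1+O(L(r+L)/n)$, so we may replace $Q$ by $Q'$ at the cost of this factor.

The case $P'=P$ contributes $O(n(d-1)^{-L})=O(n^{-2})$. Otherwise the shared edges form maximal runs along $P'$, with disjoint vertex sets. Compatibility forces a nonempty initial run and a nonempty final run.

- An initial run of $j$ edges requires $j$ specified entries and $j-1$ specified exits. Its last exit must differ from that of $P$, since otherwise compatibility would extend the run. Summed over $j$, its contribution is at most $\sum_{j\ge1}(d-1)^{-(j-1)}\frac{d-2}{d-1}=1$. The same holds for the final run.
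- An interior run of $j$ edges has at most $L$ positions. It starts at one of at most $2L$ half-edges used by $P$, and then requires $j$ specified entries and $j-1$ specified exits. Summed over $j$ and the position, it contributes $O(L^2/n)$. Any number of interior runs together contribute a factor $\exp(O(L^2/n))$.

Hence $\chi^2=O(L(r+L)/n)$, and the distance is $O(n^{-0.45}\log n)$. ∎

### 3.2 Crossing construction

For the rest of Section 3, fix a steady normal form. Let $\ell$ be the least integer with $|t|^\ell\le z^{1/4}$, and put $\tau=|t|^\ell$. Then
$$\tau\le n^{-1/(16d+16)},\qquad z\le\tau^4/|t|^4.$$
Since $\ell=\Theta(\log n)$, there is a constant $J\ge1$ with $(J+1)\ell\ge3\log_2n$. Since $t\ne0,1$, we can choose $b\in\{0,1\}$ such that
$$\gamma=t^b(s^2-2t^{4+b})\ne0.$$

Let $M,N\ge2$ and let $W:[N]^2\to\{0,\dots,N\}$. We build a *block* that imitates two crossing lines. One line carries a value $x$, the other carries a value $y$, and the crossing has weight $W(x,y)$. The directions $1,2,3,4$ stand for west, east, north and south.

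A *site* is a tuple $p=(x,y,i,\sigma,\mu)$ with
$$1\le i\le W(x,y),\qquad \sigma\in\{\pm1\}^4,\quad \sigma_1\sigma_2\sigma_3\sigma_4=1,\qquad \mu\in[M]^{4\times J}.$$
Its *label* is $x$ in directions 1 and 2, and $y$ in directions 3 and 4. Let $h$ be least with $2^h\ge8N^3M^{4J}$. The block has the following parts. All half-edges not mentioned are free.

- **Junctions.** Each site has a path on $b+2$ vertices. Its first vertex has two half-edges called legs 1 and 2, and its last vertex has legs 3 and 4.
- **Collectors.** For each direction $j$ and each $x\in[N]$ there is a complete binary tree with $h$ levels of vertices. Its root has a half-edge called *port* $(j,x)$. Each bottom vertex has two half-edges called *sockets*. Unused sockets are free.
- **Wires.** Leg $j$ of each site is joined by a wire to its own socket, in the collector for direction $j$ and the site's label. The wire consists of *segments* numbered $0,\dots,J$, each a path on $\ell$ vertices.
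- **Switches.** Switch number $c\in[J]$ of a wire lies between segments $c-1$ and $c$, and has two auxiliary vertices. When it is *on*, the two segment ends are joined to each other, and so are the two auxiliary vertices. When it is *off*, each segment end is joined to its own auxiliary vertex.

The switches numbered $c$ in direction $j$ form the *class* $(j,c)$. A *state* is an array $\omega\in[M]^{4\times J}$. In state $\omega$, the switch of site $p$ in class $(j,c)$ is on exactly when $\mu_{j,c}\le\omega_{j,c}$. There is one exception: if $c=1$ and $\sigma_j=-1$, it is on exactly when $\mu_{j,c}>\omega_{j,c}$. The free half-edges do not depend on the state.

Let $B_\omega$ be the signature of the block, as a function of its ports and free half-edges. In its norm we also sum over port assignments, with no factor $z$ for the ports.

Given states $a,a'$ with $a>a'$ in every coordinate, a *corner* is a state that agrees with $a$ or $a'$ in each coordinate. Put
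$$\partial B=\sum_{\text{corners }\omega}(-1)^{\#\{\text{coordinates where }\omega=a'\}}B_\omega .$$

The *ideal signature* $I_W$ is zero unless all free half-edges are inactive and there is exactly one active port $(j,x_j)$ in each direction. In that case its value is $[x_1=x_2]\,[x_3=x_4]\,W(x_1,x_3)$.

**Lemma 3.2.** *There is a constant $C_1$, depending only on the normal form and the absolute value, such that the following holds. Suppose $\delta=(MN\log n)^{C_1}\tau\le1$. Then*
$$\|B_\omega-\mathbf 1\|\le\delta\qquad\text{and}\qquad\|\partial B/U-I_W\|\le\delta,$$
*where $\varphi_0=4(J+1)$ and $U=8\gamma\,t^{4h+\ell\varphi_0}\prod_{j,c}(a_{j,c}-a'_{j,c})$.*

*Proof.* A *configuration* assigns bits to all half-edges, agreeing across every edge that is not part of a switch. Its weight is the product of the vertex values and does not depend on the state. We consider only configurations of nonzero weight.

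A segment or auxiliary vertex is *disturbed* if it has an active free half-edge. An undisturbed auxiliary vertex is entirely inactive. An undisturbed segment is either entirely inactive or *full*, meaning active along its whole length. Let $\varphi$ be the number of full segments and $u$ the number of active free half-edges. The weight has absolute value at most $\tau^\varphi$.

*Counting configurations.* We claim there are at most $A^{\varphi+u}$ configurations with given $\varphi$ and $u$, where $A=(MN\log n)^{O(1)}$.

First choose the full segments and the active free half-edges. Along a disturbed segment, activity can change only at a vertex with an active free half-edge. So the disturbed segments and auxiliary vertices have at most $4^u$ possibilities. This determines all legs and sockets.

At most $\varphi+u$ junctions have an active leg or free half-edge, and each has at most four possibilities. The other junctions are inactive.

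In a collector, following active edges downward must end at a vertex with an active socket or free half-edge. There are at most $\varphi+u$ such vertices. All active collector edges and ports lie on their paths to the roots, which leaves at most $2^{h(\varphi+u)}$ possibilities. This proves the claim.

By taking $C_1$ large we may assume that $A\tau$ and $\tau/|t|^4$ are at most $1/2$. The only configuration with $\varphi=u=0$ is the inactive one. Therefore
$$\|B_\omega-\mathbf 1\|\le\sum_{\varphi+u\ge1}A^{\varphi+u}\tau^\varphi z^u=O(A\tau),$$
which gives the first bound.

*Effect of the difference.* For a given configuration, let $\chi_{j,c}(\omega)$ be 1 if it agrees across all switch edges of class $(j,c)$ in state $\omega$, and 0 otherwise. The configuration enters $\partial B$ with coefficient
$$\prod_{j,c}\big(\chi_{j,c}(a)-\chi_{j,c}(a')\big)\in\{0,\pm1\}.$$
Call a switch *moving* if its position differs between $a$ and $a'$. If the coefficient is nonzero, every class contains a moving switch with an active half-edge. If the two segments and two auxiliary vertices of that switch are undisturbed, the configuration is consistent only with the switch being on, and both segments are full.

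It follows that if no segment numbered $c$ in direction $j$ is full, then one of the chosen switches in an adjacent class has a disturbed segment or auxiliary vertex. One active free half-edge accounts in this way for at most three pairs $(j,c)$. Hence
$$\varphi\ge\varphi_0-3u.$$
The configurations with $u\ge1$ or $\varphi>\varphi_0$ therefore contribute, in norm, at most
$$2(A\tau)^{\varphi_0+1}+\sum_{u\ge1}2(A\tau)^{\varphi_0-3u}(Az)^u=O\big(A^{\varphi_0+1}\tau^{\varphi_0+1}\big).$$
Since $|U|\ge\tau^{\varphi_0}(MN)^{-O(1)}$, this is at most $\delta|U|$.

*The main term.* It remains to sum over configurations with $u=0$ and $\varphi=\varphi_0$. In each direction $j$ the full segments then form one whole wire, all of whose switches are moving. Let $p_j$ be its site. The switches are moving exactly when $a'_{j,c}<\mu_{j,c}(p_j)\le a_{j,c}$ for all $c$. The coefficient of the configuration is $\prod_j\sigma_j(p_j)$.

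In each direction, the path from the active socket to its port is forced to be active. The wires and collectors thus contribute $t^{4h+\ell\varphi_0}$.

Let $e_S$ be the value of a junction whose set of active legs is $S$. Then $e_\emptyset=1$, singletons have value zero, and
$$e_{12}=e_{34}=t,\qquad e_{13}=e_{14}=e_{23}=e_{24}=t^{2+b},\qquad e_{1234}=t^2+s^2t^b.$$
So the product of all junction values is
$$\sum_{\{ij\mid i'j'\}}e_{ij}\,e_{i'j'}\,[p_i=p_j]\,[p_{i'}=p_{j'}]\;+\;\gamma\,[p_1=p_2=p_3=p_4],$$
where the sum is over the three pairings of $\{1,2,3,4\}$.

Fix the active ports and sum over the sites. A pairing term has a factor $\sum_p\sigma_i(p)\sigma_j(p)$, over sites with prescribed labels and prescribed ranges for $\mu$. Changing the signs of $\sigma_i$ and $\sigma_{i'}$ permutes these sites and negates the summand, so the factor vanishes. In the last term all four wires share a site, and the sign is $+1$. The choices of $i$, $\sigma$ and $\mu$ give $8\,W(x,y)\prod(a_{j,c}-a'_{j,c})$. The main term is therefore exactly $U I_W$. ∎

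### 3.3 Grid construction

Let $\Gamma$ be a simple graph on $[N]$, let $k\ge2$, and let $X_1,\dots,X_k\subseteq[N]$. A *solution* is a tuple $(x_1,\dots,x_k)\in\prod_i X_i$ of pairwise adjacent vertices. Fix an index $i^*\in[k]$.

Arrange $k^4$ blocks in a $k^2\times k^2$ torus. Join each east port to the west port with the same label in the next block of its row. Join south ports to north ports in the same way. Divide the rows into $k$ groups of $k$, and likewise the columns. A block in row group $i$ and column group $i'$ has
$$W(x,y)=\begin{cases}[\,x=y\in X_i\,]& i=i',\\ [\,x\text{ is adjacent to }y\,]& i\ne i'.\end{cases}$$
In one block with $i=i'=i^*$, multiply $W(x,y)$ by $x$.

Each block has its own classes, so there are $D=4Jk^4$ classes in all. For a state $\omega\in[M]^D$ let $\Lambda_\omega$ be the resulting fragment, and also its signature. For $a>a'$ define $\partial\Lambda$ as the alternating sum over all $2^D$ corners. It is the contraction of the tensors $\partial B$ of the blocks. Let $\widehat U$ be the product of their constants $U$.

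**Lemma 3.3.** *Suppose there is exactly one solution, and let $v=x_{i^*}$. If $N^4\delta\le1$, then*
$$\Psi=\partial\Lambda/\widehat U-v\Lambda_a\qquad\text{satisfies}\qquad\|\Psi\|\le2^{k^4+1}N^4\delta .$$

*Proof.* For each block write $\partial B/U=I_W+E$ with $\|E\|\le\delta$, and expand the contraction. Let $S$ be the set of blocks that take the term $E$.

If $S$ is empty, every row and column carries one value. The blocks with $i=i'$ make these values equal within each group, and the other blocks make them a solution. This term is $v\mathbf 1$.

For nonempty $S$, the term has norm at most $\delta^{|S|}R$. Here $R$ is the largest value of the contraction of the remaining ideal blocks, over all assignments to the ports of $S$. Call a row or column *broken* if it meets $S$, and *intact* otherwise. Values along broken lines are determined by the ports of $S$. So $R$ is at most $N$ times the number of valid assignments of values to the intact lines.

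If a group has both an intact row and an intact column, then all its intact lines carry the same value.

- If $|S|<k$, every group is of this kind, and the $k$ values form a solution. Hence $R\le N$.
- If $|S|\ge k$, a group not of this kind has at least $k$ broken lines, and so no more intact lines than broken ones. There are at most $2|S|$ broken lines in all. Hence $R\le N^{1+k+2|S|}\le N^{4|S|}$.

In both cases the term has norm at most $N^4\delta$. Thus $\|\partial\Lambda/\widehat U-v\mathbf 1\|\le2^{k^4}N^4\delta$. The first bound of Lemma 3.2 gives $\|\Lambda_a-\mathbf 1\|\le(1+\delta)^{k^4}-1\le2^{k^4}\delta$. Since $|v|\le N$, the lemma follows. ∎

**Theorem 3.4.** *If $f$ has a steady normal form, then $\mathrm{Holant}_f$ is W[1]-hard on average.*

*Proof.* Suppose a polynomial-time algorithm solves the problem on a constant fraction of the $d$-regular graphs. It then also succeeds with constant probability in the configuration model. Call a graph together with a coin string *good* if the algorithm is correct on it and $|Z(G)|\ge cY_n$. By (S1), we can fix $c>0$ and a rational $\varepsilon>0$ so that this has probability at least $2\varepsilon$ for all large $n$.

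Put
$$p=\varepsilon^{2^D}/4,\qquad M=\lceil D/p\rceil .$$
Let $n$ be the least even integer that is at least $N^{C_2}$. The constant $C_2$ will be large but independent of $k$.

The fragments $\Lambda_\omega$ have $O(k^4M^{4J}N^4\log n)$ vertices. This is at most $n^{1/10}$ once $N$ exceeds a computable function of $k$. Every $\Lambda_\omega$ becomes a forest when we delete the segments of the wires whose switches are all on. So Lemma 3.1 applies to every state.

*Reading one coordinate.* Suppose there is exactly one solution. Plant all the $\Lambda_\omega$ with the same placement and the same remainder, obtaining graphs $G_\omega$. Use one coin string for all of them. By Lemma 3.1, each $G_\omega$ is good with probability at least $\varepsilon$. So the fraction $\alpha$ of good states has $\mathbb E\alpha\ge\varepsilon$.

Choose $a,a'\in[M]^D$ independently and uniformly. Apply the Cauchy–Schwarz inequality once in each coordinate, as in the counting argument for complete multipartite hypergraphs [27]. This shows that all $2^D$ corners are good with probability at least
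$$\mathbb E\,\alpha^{2^D}\ge\varepsilon^{2^D}=4p.$$
The probability that $a$ and $a'$ agree in some coordinate is at most $p$. If they do not, exchange coordinates so that $a>a'$. This leaves the set of corners unchanged.

The states $a,a'$ are independent of $T$. By (S2) and Markov's inequality, $|\langle\Psi,T\rangle|\le C_0\|\Psi\|Y_n/p$ except with probability $p$. So with probability at least $2p$, the algorithm is correct at every corner and
$$\left|\frac{\sum_{\text{corners}}\pm Z(G_\omega)}{\widehat U\,Z(G_a)}-v\right|=\frac{|\langle\Psi,T\rangle|}{|Z(G_a)|}\le\frac{C_0\,2^{k^4+1}}{cp}\,N^4(MN\log n)^{C_1}\,n^{-1/(16d+16)} .$$
The scalar relating $Z$ to $\mathrm{Holant}_f$ cancels in the ratio.

No exponent of $N$ or $n$ on the right depends on $k$. We can therefore choose $C_2$ independently of $k$ so that, for $N$ above a computable function of $k$, we have $N^4\delta\le1$ and the right side is less than half the minimum distance between integers of $[N]$. Rounding then recovers $v$.

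*Finding a clique.* Repeat this independently for $i^*=1,\dots,k$, and accept only if the resulting vertices form a clique. If there is exactly one solution, we accept with probability at least $(2p)^k$.

To obtain a unique solution we use isolation, as in [21]. For each $i$, choose $j$ uniformly from $\{1,\dots,\lceil\log_2N\rceil+1\}$. Put each vertex into $X_i$ independently with probability $2^{-j}$.

Suppose $X_1,\dots,X_{i-1}$ have been chosen and some ordered $k$-clique has survived. Let $P$ be the set of $i$-th coordinates of the survivors. If $2^{j-2}<|P|\le2^{j-1}$, then $|P\cap X_i|=1$ with probability at least $1/8$. So if $\Gamma$ has a $k$-clique, there is exactly one solution with probability at least $(8\log_2N+16)^{-k}$.

Since $(\log N)^k\le C(k)N$ for a computable $C$, repetition gives constant success probability in time $C'(k)N^{O(1)}$. Instances with $N$ below the computable threshold are solved by brute force. ∎

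## 4. Nonnegative Signatures

We now verify steadiness. Moments in the configuration model are integrals over spheres.

**Lemma 4.1.** *Let $A$ be a real tensor with $2m$ indices, each ranging over $q$ values. Its contraction, averaged over all pairings of the indices, equals*
$$c_{q,m}\operatorname*{avg}_{u\in S^{q-1}}A(u,\dots,u),\qquad c_{q,m}=\prod_{j<m}\frac{q+2j}{1+2j}.$$
*In particular $c_{2,m}\sim\sqrt{\pi m}$ and $c_{4,m}\sim\sqrt\pi\,m^{3/2}$.*

*Proof.* By Wick's formula, the sum over the $(2m-1)!!$ pairings is $\mathbb E\,A(\xi,\dots,\xi)$ for a standard Gaussian vector $\xi$. Now use homogeneity and $\mathbb E|\xi|^{2m}=\prod_{j<m}(q+2j)$. ∎

Let $f\ne0$ be nonnegative, scaled so that the maximum of $|f(u)|$ on the real unit circle is 1. By Banach's theorem [1], $|f(u_1,\dots,u_d)|\le1$ for all real unit vectors $u_i$.

A *peak* is a unit vector with $|f(u)|=1$. A *symmetry* is a real orthogonal map $\sigma$ with $f\circ\sigma=\pm f$. We say that $f$ has *one peak up to symmetry* if the peaks are finite in number and the symmetries act transitively on them. In that case the peaks are algebraic whenever $f$ is.

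There is always a nonnegative peak $u$. It is a critical point on the circle, so in the basis $(u,u^\perp)$ the signature is $[1,0,t,s,\dots]$.

The square of the Holant is the Holant of $F=f\otimes f$, which we regard as a polynomial on real $2\times2$ matrices. The inequality in part 2 below is the known multiplicativity of the injective norm for nonnegative tensors [25]. Norm multiplicativity was used for second moments of spin systems in [9].

**Lemma 4.2.** *With this notation:*

1. *$|t|\le1/(d-1)$.*
2. *$|F(R)|\le1$ whenever $R$ has Frobenius norm 1, with equality only if $R=u\otimes v$ for peaks $u,v$.*

*Proof.* (1) At angle $\alpha$ from the peak, $f=1-\frac d2(1-(d-1)t)\alpha^2+O(\alpha^3)$. Hence $t\le1/(d-1)$.

If $u$ is a coordinate vector, then $t$ is an entry of $f$ and so is nonnegative. Otherwise give $a\in\{0,1\}^d$ the probability $f(a)\prod_iu_{a_i}$, and put $\phi_i=u^\perp_{a_i}/u_{a_i}$. Since $f(\cdot,u,\dots,u)=u$, we have $\Pr[a_i=j]=u_j^2$. Therefore
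$$\mathbb E\phi_i=0,\qquad\mathbb E\phi_i^2=1,\qquad\mathbb E\phi_i\phi_j=t\quad(i\ne j).\tag{4.1}$$
Now $\mathbb E(\sum_i\phi_i)^2\ge0$ gives $t\ge-1/(d-1)$.

(2) Let $R_0,R_1$ be the rows of $R$. In the original basis,
$$|F(R)|=\Big|\sum_af(a)\,f(R_{a_1},\dots,R_{a_d})\Big|\le f(|R_0|,|R_1|)\le1 .$$
For rank one the claim follows from $F(u\otimes v)=f(u)f(v)$.

Suppose equality holds for $R$ of rank two. Then $f$ has a peak with both coordinates nonzero, so $f_j>0$ for some $0<j<d$. Equality therefore gives $|f(v_1,\dots,v_d)|=1$ for unit vectors $v_i$ with $v_1,v_2$ linearly independent. The symmetric matrix $S=f(\cdot,\cdot,v_3,\dots,v_d)$ has norm 1 and exchanges $v_1$ with $\pm v_2$. So its eigenvalues are $1$ and $-1$. Call a tuple $(v_3,\dots,v_d)$ with this eigenvalue property *reflecting*.

For every unit vector $w$ we have $|f(Sw,v_3,w,v_4,\dots,v_d)|=1$. By the same argument, $(w,v_4,\dots,v_d)$ is reflecting whenever $Sw\ne\pm v_3$, and by continuity for all $w$. Replacing one vector at a time shows that every tuple of unit vectors is reflecting. Taking traces at coordinate vectors gives $f_j+f_{j+2}=0$ for $0\le j\le d-2$. Since $f$ is nonnegative, $f=0$, a contradiction. ∎

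For (S1) we use the small subgraph conditioning method of Robinson and Wormald [19], in the following form due to Janson [13, Theorem 1]. Let $Z\ge0$ be a random variable in the configuration model with $\mathbb EZ>0$. Let $\delta_i>-1$ satisfy $\sum\lambda_i\delta_i^2<\infty$. Suppose that for every finitely supported sequence $(j_i)$, with $(C)_j$ denoting a falling factorial,
$$\frac{\mathbb E\big[Z\prod_i(C_i)_{j_i}\big]}{\mathbb EZ}\to\prod_i\big(\lambda_i(1+\delta_i)\big)^{j_i},\qquad\frac{\mathbb EZ^2}{(\mathbb EZ)^2}\to\exp\Big(\sum_i\lambda_i\delta_i^2\Big).\tag{4.2}$$
Then $Z/\mathbb EZ$ converges in distribution to an almost surely positive random variable.

**Theorem 4.3.** *Let $f$ be nonnegative and algebraic, with one peak up to symmetry and $t\ne0$. Then its normal form is steady, and so $\mathrm{Holant}_f$ is W[1]-hard on average.*

*Proof.* The bounds on the entries follow from Banach's theorem and Lemma 4.2. We take $Y_n=\mathbb EZ$ and work in the basis of the normal form. Let $\nu$ be the number of peaks and put $m=dn/2$.

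*First moment.* Let $u_\alpha=(\cos\alpha,\sin\alpha)$, and let $f_j(\alpha)$ be the entries of $f$ in the basis $(u_\alpha,u_\alpha^\perp)$. Then $f_0'(\alpha)=d\,f_1(\alpha)$. The function $f_1(\alpha)$ is a nonzero form of degree $d$ in $\cos\alpha$ and $\sin\alpha$, so it vanishes at 0 to order at most $d$. Hence
$$H(\alpha)=-\log f_0(\alpha)\sim c\,\alpha^e$$
for some $c>0$ and an even $e$ with $2\le e\le d+1$. Moreover $f_1(\alpha)^2=O(H(\alpha))$.

Let $\mathcal I_n$ be the integral of $\exp(-nH)$ over a small fixed neighborhood of 0. It is asymptotic to a constant times $n^{-1/e}$. Lemma 4.1 gives
$$Y_n\sim\sqrt{\pi m}\;\frac{\nu\,\mathcal I_n}{2\pi}.$$
In particular $Y_n$ is bounded below by a positive constant.

*Second moment.* By Lemma 4.2, $|F|$ has $\nu^2/2$ maximizers on $S^3$, and symmetries permute them transitively. Near $u_0\otimes u_0$ use the coordinates
$$R=\cos\theta\;u_\alpha\otimes u_\beta+\sin\theta\;u_\alpha^\perp\otimes u_\beta^\perp,$$
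which are orthonormal at the origin. Then
$$F(R)=\sum_j\binom dj\cos^{d-j}\theta\,\sin^j\theta\;f_j(\alpha)f_j(\beta).$$
The term $j=1$ is $O\big(|\theta|(H(\alpha)+H(\beta))\big)$. Put $\rho=1-(d-1)t^2$, which is positive by Lemma 4.2. As $(\alpha,\beta,\theta)\to0$,
$$-\log F(R)=(1+o(1))\Big(H(\alpha)+H(\beta)+\tfrac d2\rho\,\theta^2\Big).\tag{4.3}$$
The sphere $S^3$ has volume $2\pi^2$. Laplace's method gives
$$\mathbb EZ^2\sim\sqrt\pi\,m^{3/2}\cdot\frac{\nu^2/2}{2\pi^2}\cdot\mathcal I_n^2\sqrt{\frac{\pi}{m\rho}}\sim\rho^{-1/2}\,Y_n^2 .\tag{4.4}$$

*Condition (S1).* Condition on the presence of a fixed fragment $\Lambda$ with $r=O(1)$ vertices. By Lemma 4.1, the conditional mean of $Z$ is $c_{2,m-O(1)}$ times the average of $f(u)^{n-r}\Lambda(u,\dots,u)$.

A symmetry with $f\circ\sigma=\pm f$ multiplies $\Lambda$ by $(\pm1)^r$. Since $n$ is even, the integrand is invariant under symmetries. It concentrates at the peaks, so the conditional mean is $(\Lambda(0)+o(1))Y_n$.

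For a union of vertex-disjoint cycles, $\Lambda(0)$ is the product of the factors $1+t^i$ over their lengths $i$. Tuples of distinct cycles that overlap have expected number $O(1/n)$, and so contribute $O(Y_n/n)$. This proves the first part of (4.2) with $\delta_i=t^i$. The second part follows from (4.4), because $\sum_i\lambda_it^{2i}=-\frac12\log\rho$. Janson's theorem now gives (S1).

*Condition (S2).* By Lemma 4.1, for some $m'\sim m$,
$$\mathbb E\langle\Psi,T\rangle^2=c_{4,m'}\operatorname*{avg}_{R\in S^3}F(R)^{n-r}\sum_{\zeta,\zeta'}\Psi(\zeta)\Psi(\zeta')\prod_iR_{\zeta_i\zeta'_i}.$$
The absolute value of the integrand is invariant under symmetries.

Within distance $z^2$ of $u_0\otimes u_0$, every entry of $R$ except $R_{00}$ has absolute value at most $z^2$. There $\prod_i|R_{\zeta_i\zeta_i'}|\le z^{|\zeta|+|\zeta'|}$, so the double sum is at most $\|\Psi\|^2$ in absolute value. By the computation in (4.4), the neighborhoods of all the maximizers contribute $O(Y_n^2\|\Psi\|^2)$.

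Outside these neighborhoods, (4.3) and compactness give
$$|F|^{n-r}\le\exp\big(-\Omega(nz^{2(d+1)})\big)=\exp\big(-\Omega(\sqrt n)\big).$$
The double sum is at most $z^{-2dr}\|\Psi\|^2=\exp(O(n^{1/10}\log n))\|\Psi\|^2$ everywhere. So this region contributes $o(\|\Psi\|^2)$. Condition (S2) follows by the Cauchy–Schwarz inequality. ∎

**Proof of Theorem 1.1.** We may assume $f\ne0$. Since $f$ is odd, it is not constant on the circle, so it has finitely many peaks. The map $-I$ is a symmetry.

Suppose $u\ne v$ are peaks with $f(u)=f(v)=1$. They are linearly independent. Let $\sigma$ be the reflection exchanging them. The gradients of $f$ at $u$ and $v$ are $3u$ and $3v$. So the binary cubic $f\circ\sigma-f$ has a double root at each of $u$ and $v$, and is therefore zero. Thus $f$ has one peak up to symmetry.

The equation in the theorem says that the matrices $f(w,\cdot,\cdot)$ commute with one another. This property is invariant under scaling and orthogonal changes of basis. For $[1,0,t,s]$ it reads $t=t^2$, which means $t=0$ because $|t|\le1/2$.

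If $t=0$, a connected component with $j$ vertices contributes $1+s^j$, and the Holant is computable in polynomial time. If $t\ne0$, Theorem 4.3 applies. ∎

**Proof of Theorem 1.2.** For perfect matchings the polynomial is $d\,x^{d-1}y$. Its peaks are $(\pm\sqrt{1-1/d},\pm\sqrt{1/d})$, and sign changes of the coordinates are symmetries.

For matchings the polynomial is $x^d+d\,x^{d-1}y$. At a peak the two terms have the same sign, and $w=y/x$ is the unique positive root of $(d-1)w^2+w-1$. So there are two peaks, exchanged by $-I$.

In both cases the nonnegative peak has two positive coordinates. By (4.1), $t$ is the correlation of the bits $a_1$ and $a_2$. Each is 1 with positive probability and they are never both 1, so $t<0$. Theorem 4.3 applies. ∎

## 5. Complex Edge Functions

Edge functions usually give complex normal forms. We handle them by comparison with the real signature
$$f^+=[1,0,|t|,|s|,\dots].$$
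Call a normal form *damped* if $t\ne0$ and, for some $c>0$,
$$f^+(x,y)\le1-cy^2\qquad\text{whenever }x,y\ge0\text{ and }x^2+y^2=1.\tag{5.1}$$
The absolute value used to define $f^+$ may be $\mathfrak p$-adic.

**Lemma 5.1.** *A damped normal form is steady, with $Y_n=1$.*

*Proof.* Banach's theorem and Lemma 4.2, applied to $f^+$, show that all entries have absolute value at most 1 and that $|t|\le1/2$.

For (S2), let $\Psi^+$ be the entrywise absolute value of $\Psi$. The triangle inequality and Lemma 4.1 give
$$\mathbb E|\langle\Psi,T\rangle|\le O(\sqrt n)\operatorname*{avg}_{u=(x,y)\in S^1}(1-cy^2)^{n-r}\,|\Psi^+(u,\dots,u)| .$$
Where $|y|\le z$, the last factor is at most $\|\Psi\|$, and this region contributes $O(\|\Psi\|)$. Elsewhere the last factor is at most $z^{-dr}\|\Psi\|$, while $(1-cy^2)^{n-r}\le\exp(-\Omega(\sqrt n))$. This proves (S2).

For (S1), write $Z(G)=\sum_Sw(S)$, where $S$ is the set of active edges. Let $v(S)$ be the number of vertices that $S$ touches. For $\theta>1$ close to 1, multiplying the entries of $f^+$ of index at least 2 by $\theta$ preserves (5.1), with a smaller $c$. So Lemma 4.1 gives
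$$\mathbb E\sum_S\theta^{v(S)}|w(S)|=O(1).\tag{5.2}$$

Fix $L$. With probability $1-o(1)$, no connected subgraph on at most $2L$ vertices has more edges than vertices. Then the cycles of length at most $L$ are vertex-disjoint. Their unions are exactly the sets $S$ of nonzero weight whose components have at most $L$ vertices. These sets contribute $\Pi=\prod_C(1+t^{|C|})$, where $C$ ranges over the short cycles and $|C|$ is the length. Since $|t|\le1/2$,
$$|\Pi|\ge\exp\Big(-2\sum_C|t|^{|C|}\Big).$$
By (5.2), the sum in the exponent has bounded mean, uniformly in $L$. So there is $c'>0$, independent of $L$, such that $|\Pi|\ge2c'$ with probability at least $1-\eta/3$.

All other sets have $v(S)>L$. By (5.2), their total absolute weight has mean $O(\theta^{-L})$. For large $L$ it is at most $c'$ with probability at least $1-\eta/3$. This proves (S1). ∎

Next we compute normal forms for edge functions.

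**Lemma 5.2.** *Suppose $g_1\Delta\ne0$. Let $\xi$ be a root of*
$$P(X)=X(g_1X+g_2)^{d-1}-(g_0X+g_1)^{d-1}.$$
*Put $A=g_0\xi+g_1$, $B=g_1\xi+g_2$ and $q=\xi A+B$, and suppose $Bq\ne0$. Let $\kappa^2=\Delta$. Then $Z_g$ is the Holant of a signature with normal form*
$$f_j=\frac{\kappa^j\big(A^{d-j}+(-\xi)^jB^{d-j}\big)}{qB^{d-1}},\qquad\text{and}\qquad t=\frac{\Delta A^{d-2}}{B^d}\ne0 .$$

*Proof.* Put $u=(A,\kappa)/\sqrt q$ and $v=(B,-\xi\kappa)/\sqrt q$. Expanding gives $u\cdot u=g_0$, $u\cdot v=g_1$ and $v\cdot v=g_2$. Hence $Z_g$ is the Holant of $u^{\otimes d}+v^{\otimes d}$. The entries of this signature are $q^{-d/2}$ times the displayed numerators.

Since $A^{d-1}=\xi B^{d-1}$, the numerators for $j=0,1,2$ are $qB^{d-1}$, $0$ and $\Delta A^{d-2}q/B$. If $A=0$, then $\xi=0$ and so $g_1=0$. Therefore $t\ne0$. ∎

**Proof of Theorem 1.3.**

*Case 1.* Let $\mathfrak p$ be the prime ideal. If it divided both $g_0$ and $g_2$, it would divide $g_1$ and $\Theta$. By exchanging the two spins we may assume it does not divide $g_2$. Put $w=g_1/g_2$. Modulo $\mathfrak p$ we have $g_0\equiv g_2w^2$, and
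$$\Theta\equiv g_2^d(1+w^d)^2,\qquad P(X)\equiv g_2^{d-1}(wX+1)^{d-1}(X-w^{d-1}).$$
So $1+w^d\not\equiv0$, and $w^{d-1}$ is a simple root of $P$ modulo $\mathfrak p$. By Hensel's lemma it lifts to a $\mathfrak p$-integral root $\xi$, which is algebraic.

Both $B\equiv g_2(1+w^d)$ and $q\equiv g_2(1+w^d)^2$ are units. Extend the $\mathfrak p$-adic absolute value to a number field containing $\xi$, $\kappa$ and $\sqrt q$. Lemma 5.2 gives $|f_j|\le|\kappa|^j<1$ for $j\ge2$. After raising the absolute value to a large power, we have $\sum_{j\ge2}\binom dj|f_j|\le1/2$. Then
$$f^+(x,y)\le x^2+y^2/2=1-y^2/2,$$
so the normal form is damped. Apply Lemma 5.1 and Theorem 3.4.

*Case 2.* The vectors $u=(\sqrt{g_0},0)$ and $v=(g_1,\sqrt\Delta)/\sqrt{g_0}$ are nonnegative, and their inner products are $g_0,g_1,g_2$. So $Z_g=\mathrm{Holant}_f$ for the nonnegative signature $f=u^{\otimes3}+v^{\otimes3}$. The matrices $f(w,\cdot,\cdot)$ span the same space as $uu^{\mathrm T}$ and $vv^{\mathrm T}$. These do not commute, because $u$ and $v$ are neither parallel nor orthogonal. Theorem 1.1 applies.

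*Case 3.* Here $\Delta=-1$, and $P=X(X+1)^2-1$ has a root $\xi\in(0.46,0.47)$. We have $A=1$, $B=1+\xi$ and $q=1+2\xi$. With the ordinary absolute value,
$$|t|=B^{-3}<\tfrac13,\qquad|s|=\frac{1-\xi^3}{qB^2}<\tfrac14 .$$
On the nonnegative part of the unit circle,
$$f^+(x,y)\le x^3+xy^2+\tfrac14y^3=x+\tfrac14y^3\le1-\tfrac14y^2 .$$
So the normal form is damped, and Lemma 5.1 and Theorem 3.4 apply.

*Density.* For a prime $p>d$, the solutions of $\Delta\equiv0$ in $\mathbb F_p^3$ form $p+1$ lines through the origin. By the formula in case 1, $\Theta$ vanishes identically on at most $d$ of these lines, and only at the origin on the others. So a fraction at least $(p+1-d)(p-1)/p^3$ of all integer triples satisfy $p\mid\Delta$ and $p\nmid\Theta$.

By the Chinese remainder theorem, these events are independent for any finite set of primes. The sum of their densities diverges, so the triples for which no prime works have density zero. The triples with $g_1\Delta=0$ also have density zero. ∎
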